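\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\def\C{\mathbb C}\def\Q{\mathbb Q}\def\Z{\mathbb Z}\def\F{\mathbb F}
\def\D{\mathbb D}\def\M{\mathcal M}\def\G{\mathcal G}\def\OO{\mathcal O}
\DeclareMathOperator{\ord}{ord}

\title{Integrality of postcritically finite quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Benedetto and Ih conjectured that only finitely many postcritically finite
parameters of the family $z^d+c$ are $S$-integral relative to a given algebraic
parameter $\alpha$ which is not postcritically finite. They proved this when no
conjugate of $\alpha$ lies in the bifurcation locus. We prove the conjecture for
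the quadratic family and every rational $\alpha$. For an arbitrary algebraic
$\alpha$, we prove finiteness among quadratic parameters of bounded preperiod or
bounded period, in particular among centers of hyperbolic components. We also
show that at most $O(\log^*X)$ orbit types of length at most $X$ contain an
$S$-integral parameter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On the multiplicative group or on an elliptic curve over a number field, Baker,
Ih and Rumely~\cite{BIR} showed that only finitely many torsion points are
$S$-integral relative to a given non-torsion point. Ih conjectured that the same
holds for the preperiodic points of any rational map, and Petsche~\cite{Pe}
proved it when the base point lies in the Fatou set at every place. On the Julia
set, a single Galois conjugate might come so close to the base point that
equidistribution says nothing about the logarithm of the distance.

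The question has a counterpart in parameter space. Write $f_c(z):=z^2+c$ and let
$\M$ be the Mandelbrot set. A parameter $c$ is \emph{postcritically finite}, or
PCF, if $0$ has finite orbit under $f_c$. Its \emph{type} is the pair $(k,n)$
formed by the exact preperiod and the exact period of $0$. Either $k=0$ and $c$
is the \emph{center} of a hyperbolic component, or $k\geq2$ and $c$ is a
\emph{Misiurewicz parameter}. In both cases $c$ is an algebraic integer. We
denote its minimal polynomial over $\Q$ by $P_c$ and its degree by $D(c)$.

Let $K$ be a number field, $S$ a finite set of places of $K$ containing the
archimedean ones, and $\alpha\in K$. A PCF parameter $c$ is \emph{$S$-integral
relative to $\alpha$} if $|c'-\alpha|_v\geq1$ for all $v\notin S$ and all
$K$-conjugates $c'\in\C_v$ of $c$. Benedetto and Ih~\cite[Conjecture 1.2]{BI}
conjectured, for each family $z^d+c$, that there are finitely many such $c$
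unless $\alpha$ is PCF. They proved this when no complex conjugate of $\alpha$
lies in the bifurcation locus, which here is $\partial\M$. The quantitative
versions of Padhy and Rout~\cite{PR} keep this hypothesis. Our subject is the
case $\alpha\in\partial\M$.

\medskip

The easiest parameters to handle are the centers. A recurrence estimate of
Przytycki~\cite{Pr}, applied in parameter space by Okuyama~\cite{Ok} and by
Gauthier and Vigny~\cite{GV}, gives $\log|f_\alpha^n(0)|=O(n)$ on $\partial\M$.
This controls all centers of period dividing $n$ taken together. Integrality
requires a bound for each Galois orbit separately, and we obtain one.

\begin{Theorem}\label{tm:centers}
There is a constant $C>0$ such that every $\alpha\in\partial\M$ and every center
$c$ satisfy
\[\left|\frac1{D(c)}\log|P_c(\alpha)|\right|\leq C\,D(c)^{-1/9}.\]
\end{Theorem}

Here $\alpha$ need not be algebraic. For Misiurewicz parameters, the arithmetic
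of $\alpha$ enters the argument.

\subsection*{Statement of the main results}
The rational PCF parameters are $0$, $-1$ and $-2$. Our main result settles the
quadratic case of the conjecture at all other rational parameters.

\begin{Theorem}\label{tm:rational}
Let $\alpha\in\Q\setminus\{0,-1,-2\}$. For any $K$ and $S$ as above, only
finitely many PCF parameters are $S$-integral relative to $\alpha$.
\end{Theorem}

This covers the boundary points $1/4$, $-3/4$, $-5/4$ and $-7/4$. It also applies
to a parameter such as $-3/2$ without our having to locate it in $\M$.

For general $\alpha$ we prove the following. We write $\log^*X$ for the number of
times the logarithm must be applied to $X$ to reach a value at most $1$.

\begin{Theorem}\label{tm:general}
Let $\alpha\in K$ be a parameter which is not PCF, and let $\mathcal T$ be the set
of types of the PCF parameters which are $S$-integral relative to $\alpha$.
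\begin{enumerate}
\item For each $B$, only finitely many $(k,n)\in\mathcal T$ satisfy
$\min(k,n)\leq B$. In particular, only finitely many centers are $S$-integral
relative to $\alpha$.
\item The number of $(k,n)\in\mathcal T$ with $k+n\leq X$ is $O(\log^*X)$.
\end{enumerate}
\end{Theorem}

The proofs compare the distance from $\alpha$ to a Galois orbit with the size of
that orbit. The distance is bounded below by Przytycki's estimate for centers,
and by Silverman's dynamical form of Roth's theorem~\cite{Si} when $k$ or $n$ is
fixed. Szpiro and Tucker~\cite{ST} used Roth's theorem in this way for full sets
of periodic points.

To bound the size of the orbit, we lift it to the dynatomic curve by marking a
point of the postcritical cycle. Modulo $2$, moving along the cycle acts as the
Frobenius, so the lifted points accumulate in a few $2$-adic disks, at least $n$
in each. We exploit this with auxiliary polynomials. For Misiurewicz parameters
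we count these polynomials with the box principle of Perelli and
Zannier~\cite{PZ}, in the form given by Calegari, Dimitrov and
Tang~\cite[Appendix B]{CDT}. Frobenius congruences for $z^2+c$ also underlie
recent lower bounds for canonical heights, see~\cite{Me}. We only prove the degree
bounds that the application needs. For irreducibility in periods at most $3$, see
\cite{BEK,Go}.

Roth's theorem is not enough when $k$ and $n$ both tend to infinity. In that
range we prove Theorem~\ref{tm:rational} by computing the $2$-adic logarithm of
the value of a Misiurewicz polynomial at $\alpha$.

\subsection*{Perspectives}
We do not prove the whole conjecture. Degrees $d\geq3$ are not treated, and for
irrational $\alpha$ Theorem~\ref{tm:general} leaves room for a very sparse
sequence of types with $k,n\to\infty$. By the proof in
Section~\ref{sec:general}, the quadratic case would follow from the inequality
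\[|f_\alpha^{k+n}(0)-f_\alpha^k(0)|\geq\exp(-o(2^{k+n}))\]
at the archimedean places. We cannot prove it when both indices grow.

\subsection*{Structure of the article}
Section~\ref{sec:background} collects the results we quote.
Section~\ref{sec:prelim} contains the distance estimates, a criterion for
finiteness, and the construction of the $2$-adic disks. Centers are studied in
Section~\ref{sec:centers}, which proves Theorem~\ref{tm:centers}, and Misiurewicz
parameters in Section~\ref{sec:mis}. Theorems~\ref{tm:general}
and~\ref{tm:rational} are proved in Sections~\ref{sec:general}
and~\ref{sec:rational}.

\section{Background material}\label{sec:background}

We fix notation and state the known results used below. The letter $C$ denotes a
positive constant which may change from line to line. It is absolute in
Sections~\ref{sec:background}--\ref{sec:general}. Conjugates are taken over $\Q$
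unless we say otherwise.

\subsection{Dynatomic curves}
Let $\mu$ be the M\"obius function and set
\[\Phi_n(c,z):=\prod_{m|n}(f_c^m(z)-z)^{\mu(n/m)},\qquad
\nu(n):=\sum_{m|n}\mu(n/m)2^m\geq2^{n-1}.\]
The polynomial $\Phi_n\in\Z[c,z]$ is monic of degree $\nu(n)$ in $z$. By a
theorem of Bousch~\cite{Bo} (see also~\cite{BT}), it is irreducible over $\C$. Let
$Y_n:=\{\Phi_n=0\}$. If $z$ has exact period $n$ under $f_c$, then $(c,z)\in Y_n$,
and $(c,z)\in Y_m$ only if $n|m$.

\subsection{Misiurewicz polynomials}
Let $Q_j(c):=f_c^j(0)$, which is monic of degree $2^{j-1}$ for $j\geq1$. The set
$\M$, and the filled Julia set of $f_c$ for $c\in\M$, are full continua of
capacity $1$ contained in $\overline\D(0,2)$. The conjugates of a PCF parameter
have the same type, so they lie in $\M$. Hence $D(c)\to\infty$ along any sequence
of distinct PCF parameters. A Misiurewicz parameter belongs to $\partial\M$, its
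postcritical cycle is repelling (see~\cite{DH}), and it satisfies
$Q_{k+n-1}(c)=-Q_{k-1}(c)$.

For $k\geq2$ and $n\geq1$, set $\chi:=1$ if $n|k-1$ and $\chi:=0$ otherwise, and
define
\begin{equation}\label{eq:G}
\G_{k,n}:=\prod_{m|n}\left(\frac{Q_{k+m-1}+Q_{k-1}}{Q_m^{\chi}}\right)^{\mu(n/m)},
\qquad M_{k,n}:=2^{k-1}-\chi.
\end{equation}
We use the following facts, see \cite{Go} and \cite[Theorems 1.1 and 2.1]{BG}.

\begin{theorem}\label{tm:BG}
$\G_{k,n}$ is a monic polynomial in $\Z[c]$ of degree $M_{k,n}\nu(n)/2$. Its roots
are simple and are the parameters of type $(k,n)$. If $c$ is a root, then
$Q_n(c)^{M_{k,n}}/2$ is an algebraic unit. In particular, every prime of $\Q(c)$
above $2$ has ramification index at least $M_{k,n}$.
\end{theorem}

\subsection{Equidistribution and Diophantine approximation}
Let $g$ be the Green function of a full continuum $X\subset\C$ of capacity $1$.
Koebe's growth theorem gives $2\cosh g(x)-2\leq\mathrm{dist}(x,X)$, so that
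\begin{equation}\label{eq:koebe}
g(x)\leq\sqrt{\mathrm{dist}(x,X)}.
\end{equation}
Let $G$ and $\mu_\M$ be the Green function and the equilibrium measure of $\M$.
The next statement is \cite[Th\'eor\`emes 2 and 5]{FRL}, with the rate given in
the corrigendum.

\begin{theorem}[Favre--Rivera-Letelier]\label{tm:FRL}
For every PCF parameter $c$ of degree $D$ and every Lipschitz function $\varphi$
on $\overline\D(0,2)$,
\[\Bigg|\frac1D\sum_{P_c(c')=0}\varphi(c')-\int\varphi\,d\mu_\M\Bigg|
\leq C\left(\frac{\log 2D}{D}\right)^{1/2}\mathrm{Lip}(\varphi).\]
For any number field $K\subset\C$, the $K$-conjugates of a sequence of distinct
PCF parameters equidistribute towards $\mu_\M$.
\end{theorem}

For a place $v$ of $K$, let $G_v:=G$ if $v$ is archimedean and
$G_v:=\log^+|\cdot|_v$ otherwise, and let $N_v$ be the local degree. If
$\alpha\in K$ is not PCF, then $\sum_vN_vG_v(\alpha)>0$, because this sum is a
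positive multiple of the canonical height of the critical value. Let
$A_v(c,\alpha)$ be the average of $\log|c'-\alpha|_v$ over the $K$-conjugates $c'$
of $c$.

\begin{theorem}[Benedetto--Ih {\cite[Theorem 3.2]{BI}}]\label{tm:BI}
Let $\alpha\in K$ be non-PCF and let $(c_i)$ be a sequence of distinct PCF
parameters. Then $A_v(c_i,\alpha)\to G_v(\alpha)$ at every finite place, and at
every archimedean place for which $\alpha\notin\partial\M$.
\end{theorem}

Since $\infty$ is the only exceptional point of $f_\alpha$ when $\alpha\neq0$, the
following is a special case of \cite[Theorem E]{Si}.

\begin{theorem}[Silverman]\label{tm:Sil}
If $\alpha,\gamma\in\C$ are algebraic and $\alpha$ is not PCF, then
$\log^+|Q_j(\alpha)-\gamma|^{-1}=o(2^j)$ as $j\to\infty$.
\end{theorem}

\section{Preliminary results}\label{sec:prelim}

This section prepares the complex and the $2$-adic sides of the argument.

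\subsection{Distance estimates}
The second assertion below is the quadratic case of Przytycki's
estimate~\cite[Lemma 1]{Pr}, uniform in the parameter as
in~\cite[Lemma 3.1]{GV}.

\begin{lemma}\label{lm:Prz}
Let $j\geq1$. The polynomial $Q_j$ is $4^j$-Lipschitz on $\M$, and
$|Q_j|\geq5^{-j}$ on $\partial\M$.
\end{lemma}

\begin{proof}
For $c,c'\in\M$ we have
$|Q_{j+1}(c)-Q_{j+1}(c')|\leq4|Q_j(c)-Q_j(c')|+|c-c'|$, which gives the first
assertion. Let $c\in\M$ and $r:=2\cdot5^{-j}$. By induction on $i\leq j$, we have
$|f_c^i(z)-Q_i(c)|\leq5^{i-1}r^2\leq1$ for $|z|\leq r$. If $|Q_j(c)|<5^{-j}$, then
$f_c^j$ maps $\D(0,r)$ into $\D(0,9r/10)$. So $f_c$ has an attracting cycle and
$c\notin\partial\M$.
\end{proof}

\begin{lemma}\label{lm:sep}
There is $C_0>1$ such that two Misiurewicz parameters $c_1,c_2$ of different types
$(k_i,n_i)$, with $k_i+n_i\leq L$, satisfy $|c_1-c_2|\geq C_0^{-L}$.
\end{lemma}

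\begin{proof}
We use the following fact.
\begin{claim}
If $c$ is a Misiurewicz parameter of type $(k,n)$ with $k+n\leq L$, distinct
points of its postcritical cycle are at distance at least $C^{-L}$.
\end{claim}
If $n_1\neq n_2$, we may assume $n_1\nmid n_2$. Then $Q_{L+n_2}-Q_L$ vanishes at
$c_2$ and has modulus at least $C^{-L}$ at $c_1$. If $n_1=n_2$, we may assume
$k_1<k_2$. Then $Q_{k_2+n_2-1}-Q_{k_2-1}$ vanishes at $c_1$ and equals
$-2Q_{k_2-1}(c_2)$ at $c_2$. In both cases Lemma~\ref{lm:Prz} gives the result.
\end{proof}

\begin{proof}[Proof of the Claim]
We show that two very close points would produce a Levy cycle. Let $g:=f_c^n$ and
$\mathcal P:=\{Q_j(c):j\geq1\}$. Let $z,z'$ be points of the cycle with
$0<\eta:=|z-z'|<C^{-L}$. The map $g$ sends $\D(z,5^{-n})$ into $\D(z,1)$, so
$|g''|\leq8\cdot25^n$ on $\D(z,5^{-n}/2)$. Moreover $g'-1$ has mean zero on
$[z,z']$. If $C$ is large, we get $|g'-1|<1/(8L+8)$ on $\D(z,4\eta)$, and $g$ is
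injective on this disk.

As $\mathcal P$ has at most $L$ points, some circle $\gamma$ centered at $z$, with
radius in $[2\eta,3\eta]$, stays at distance at least $\eta/(2L+2)$ from
$\mathcal P$. Then $g\circ\gamma$ is homotopic to $\gamma$ in
$\C\setminus\mathcal P$. The circle surrounds $z$ and $z'$. It does not surround
all of $\mathcal P$, because $g$ is not injective on $\mathcal P$. So its homotopy
class contains a closed hyperbolic geodesic.

Lift this geodesic by the covering
$g:\C\setminus g^{-1}(\mathcal P)\to\C\setminus\mathcal P$ to a closed curve
homotopic to $\gamma$. Since $g^{-1}(\mathcal P)\supsetneq\mathcal P$, the Schwarz
lemma shows that the lift is strictly shorter than the geodesic in
$\C\setminus\mathcal P$. This is impossible.
\end{proof}

\subsection{Logarithmic singularities}
Fix $\alpha\in\partial\M$ and let
$\varphi_\delta(x):=\log\max(|x-\alpha|,\delta)$. The integral
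$\int\varphi_\delta\,d\mu_\M$ is the mean of $G$ on the circle
$|x-\alpha|=\delta$, so it lies in $[0,\sqrt\delta]$ by \eqref{eq:koebe}. For a PCF
parameter $c$ of degree $D$, summing over its conjugates gives
\begin{equation}\label{eq:split}
\frac1D\log|P_c(\alpha)|=\frac1D\sum_{c'}\varphi_\delta(c')-\Sigma_\delta(c),
\qquad\Sigma_\delta(c):=\frac1D\sum_{c'}\log^+\frac\delta{|c'-\alpha|}.
\end{equation}
As in \cite{BIR,PR}, quantitative equidistribution reduces the problem to the
nearest conjugate.

\begin{lemma}\label{lm:nearest}
If all conjugates of $c$ are at distance at least $\eta>0$ from $\alpha$, then
\[\left|\frac1D\log|P_c(\alpha)|\right|\leq CD^{-1/8}\left(1+\log^+\eta^{-1}\right).\]
\end{lemma}

\begin{proof}
Take $\delta:=D^{-1/4}$. By Theorem~\ref{tm:FRL}, the averages of
$\varphi_\delta$ and $\varphi_{2\delta}$ over the conjugates are $O(D^{-1/8})$. The
function $\varphi_{2\delta}-\varphi_\delta$ is nonnegative and equals $\log2$ on
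$\D(\alpha,\delta)$. So the proportion of conjugates in this disk is
$O(D^{-1/8})$, and we conclude by \eqref{eq:split}.
\end{proof}

The product formula argument of \cite[\S4]{BI} now gives a criterion for
finiteness.

\begin{lemma}\label{lm:criterion}
Let $\alpha\in K$ be non-PCF, and let $(c_i)$ be a sequence of distinct PCF
parameters which are $S$-integral relative to $\alpha$. Then for some embedding
$K\subset\C$ we have $\alpha\in\partial\M$ and
\[\liminf_{i\to\infty}\frac1{D(c_i)}\log|P_{c_i}(\alpha)|<0.\]
\end{lemma}

\begin{proof}
Assume the contrary, and let $v$ be an archimedean place with
$\alpha\in\partial\M$. By \eqref{eq:split} and Theorem~\ref{tm:FRL},
$\limsup\Sigma_\delta(c_i)\leq\sqrt\delta$. The $K$-conjugates of $c_i$
equidistribute, and they form a proportion at least $1/[K:\Q]$ of all its
conjugates. Hence $\liminf A_v(c_i,\alpha)\geq-[K:\Q]\sqrt\delta$ for all
$\delta>0$. Together with Theorem~\ref{tm:BI}, this gives
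$\liminf A_v(c_i,\alpha)\geq G_v(\alpha)$ at every place.

Enlarge $S$ so that $\alpha$ is an $S$-integer. Then $A_v(c_i,\alpha)$ and
$G_v(\alpha)$ vanish for $v\notin S$, and the product formula reads
$\sum_{v\in S}N_vA_v(c_i,\alpha)=0$. This contradicts
$\sum_vN_vG_v(\alpha)>0$.
\end{proof}

\subsection{Two-adic disks in the dynatomic curve}
Fix an embedding $\overline\Q\subset\C_2$. Let $\OO$ be the ring of integers of
$\C_2$, and denote reduction by a bar. Set
\[w_j(c,z):=f_c^{j+1}(z)-f_c^j(z),\qquad w:=w_0,\qquad
\mathcal A:=\Z[4c,2z,w_0,w_1,\ldots].\]
Since $w_{j+1}=w_j(w_j+2f_c^j(z))$, we have
\begin{equation}\label{eq:frob}
w_j\equiv w^{2^j}\quad\text{and}\quad w(c,Q_j(c))\equiv c^{2^j}\pmod2.
\end{equation}

\begin{lemma}\label{lm:disk}
Let $x=(c,z)\in\OO^2$, where $z$ has exact period $n$ under $f_c$. There is an
analytic map $\phi:\{|\lambda|_2<1\}\to Y_n(\C_2)$, with first coordinate
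$\lambda/2-\lambda^2/4$, such that
\begin{enumerate}
\item $F\circ\phi\in\OO[[\lambda]]$ for all $F\in\mathcal A$;
\item every $x'\in Y_n(\OO)$ with $\overline{w(x')}=\overline{w(x)}$ lies in
$\phi(2\OO)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g_\lambda(u):=u^2+\lambda u$. The translation $z=u+\lambda/2$ conjugates
$g_\lambda$ to $f_{\lambda/2-\lambda^2/4}$. Modulo $(2,\lambda)$ we have
$g_\lambda^n(u)-u\equiv u^{2^n}-u$, so Hensel's lemma gives
\[g_\lambda^n(u)-u=\prod_{\zeta\in\F_{2^n}}(u-u_\zeta(\lambda)),\qquad
u_\zeta\in\OO[[\lambda]],\quad\overline{u_\zeta(0)}=\zeta.\]
Set $\phi_\zeta(\lambda):=(\lambda/2-\lambda^2/4,\ \lambda/2+u_\zeta(\lambda))$.
The pullbacks of $4c$, $2z$ and $w_j$ are $2\lambda-\lambda^2$,
$\lambda+2u_\zeta$ and $g_\lambda^{j+1}(u_\zeta)-g_\lambda^j(u_\zeta)$. This
proves (1) for each $\phi_\zeta$.

Let $x'=(c',z')\in Y_n(\OO)$ and let $\beta\in\OO$ be a fixed point of $f_{c'}$.
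Then $x'=\phi_\zeta(2\beta)$ with $\zeta=\overline{z'-\beta}$, and
$\zeta^2+\zeta=\overline{w(x')}$. Replacing $\beta$ by the other fixed point
$1-\beta$ replaces $\zeta$ by the other solution $\zeta+1$ of this equation. So
(2) holds for $\phi:=\phi_\zeta$, where $\zeta^2+\zeta=\overline{w(x)}$.

Finally, $\Phi_m\circ\phi$ vanishes identically for some $m|n$. Since $\phi$ passes
through $x$, we have $m=n$.
\end{proof}

We shall combine this lemma with Weierstrass division: if
$h\in\OO[[\lambda]]$ vanishes to order at least $t$ at distinct points
$\lambda_1,\ldots,\lambda_s\in2\OO$, then
\begin{equation}\label{eq:schwarz}
h\in\prod_{i=1}^s(\lambda-\lambda_i)^t\cdot\OO[[\lambda]].
\end{equation}
We also need an elementary packing bound.

\begin{lemma}\label{lm:pack}
Let $K$ be a number field of degree $D$ and $q\geq1$ an integer. Choose
$R_\sigma>0$ for each $\sigma:K\to\C$, and let
$T:=q^{-1}(\prod_\sigma R_\sigma)^{1/D}$. Suppose that every difference $y$ of two
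elements of $X\subset K$ lies in $q\OO_K$ and satisfies $|\sigma y|\leq R_\sigma$
for all $\sigma$. Then $|X|\leq(1+2T)^D$, and $|X|\leq1$ if $T<1$.
\end{lemma}

\begin{proof}
A nonzero difference satisfies $\prod_\sigma|\sigma y|\geq q^D$. For the norm
$\max_\sigma|\sigma y|/R_\sigma$ on $K\otimes\mathbb R$, distinct points of $X$ are
therefore at distance between $1/T$ and $1$. It remains to compare the volumes of
balls of radii $1/(2T)$ and $1+1/(2T)$.
\end{proof}

\section{Galois orbits of centers}\label{sec:centers}

Theorem~\ref{tm:centers} will follow from Przytycki's estimate once we know that
the degree of a center is much larger than its period.

\begin{theorem}\label{tm:degcenter}
A center of period $n$ and degree $D$ satisfies $n\leq C(\log2D)^2$.
\end{theorem}

We construct many polynomials which vanish on the critical cycles of all the
conjugates, and then study their common factor.

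\subsection{Auxiliary polynomials}
Fix a center of period $n$ and degree $D$. For $0\leq j<n$, let $E_j$ be the set
of points $(c',Q_j(c'))$, where $c'$ runs over its conjugates. Each $E_j$ is a
Galois orbit. Their union $E\subset Y_n$ has $nD$ points and is invariant under
$\mathbf f(c,z):=(c,f_c(z))$.

Since $Q_n'\equiv1\pmod2$, the reductions of the conjugates form a set
$W\subset\overline\F_2$ with $D$ elements. It is stable under the Frobenius. By
\eqref{eq:frob}, the map $x\mapsto\overline{w(x)}$ is a bijection from each $E_j$
onto $W$.

For $m\geq1$, let $V_m$ be the $\Q$-vector space spanned by the $m2^{m+1}$
polynomials
\begin{equation}\label{eq:basis}
c^az^\epsilon\prod_{j\in J}w_j,\qquad 0\leq a<m,\quad\epsilon\in\{0,1\},\quad
J\subset\{0,\ldots,m-1\}.
\end{equation}
They have degree less than $2^{m+1}$ in $z$. Let $I_m\subset V_m$ be the subspace
of polynomials vanishing on $E$.

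\begin{lemma}\label{lm:codim}
The codimension $r$ of $I_m$ in $V_m$ is at most $80mD$.
\end{lemma}

\begin{proof}
Since $r\leq nD$, we may assume $n>8m$. Choose $r$ of the polynomials
\eqref{eq:basis} which are independent modulo $I_m$, and replace $c^az^\epsilon$ by
$(4c)^a(2z)^\epsilon$ in each. They now belong to $\mathcal A$ and have complex
modulus at most $2^{5m-1}$ on $E$. Their combinations with integer coefficients in
$[0,2^m)$ define $2^{mr}$ distinct functions on $E$. A difference $F$ of two such
combinations satisfies $|F|<m2^{7m}<2^{8m}$ on $E$.

Suppose that $F$ vanishes on $E_0,\ldots,E_{8m-1}$, and let $x\in E$. In
Lemma~\ref{lm:disk}, the set $\phi(2\OO)$ contains $x$ and meets every $E_j$. By
\eqref{eq:schwarz}, $F(x)\in2^{8m}\OO$. This holds for all conjugates of $x$, so
$F(x)/2^{8m}$ is an algebraic integer whose conjugates have modulus less than $1$.
Thus $F$ vanishes on $E$.

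Each of our $2^{mr}$ functions is therefore determined by its values at $8m$
points, one in each of $E_0,\ldots,E_{8m-1}$. By Lemma~\ref{lm:pack}, there are at
most $(1+2^{8m+1})^D\leq2^{10mD}$ choices for each value. Hence
$mr\leq80m^2D$.
\end{proof}

\subsection{The common factor}
Assume that $2^m>80mD$. The next proof shows that $I_m\neq0$. Let
$\Gamma_m\in\Z[c,z]$ be the primitive greatest common divisor of its elements.

\begin{lemma}\label{lm:few}
At most $40$ irreducible factors of $\Gamma_m$ in $\Z[c,z]$ vanish at some point of
$E$.
\end{lemma}

\begin{proof}
We have $\F_2[c,z]=\F_2[w][z]$ with $c=z^2+z+w$, and the $c^az^\epsilon$ form a
basis of this ring over $\F_2[w]$. By \eqref{eq:frob}, the polynomials
\eqref{eq:basis} reduce to the independent elements $c^az^\epsilon w^i$, with
$a<m$ and $i<2^m$. In their span, the reduction $\overline I$ of
$I_m\cap\Z[c,z]$ has codimension at most $80mD$. By Gauss's lemma,
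$\overline\Gamma_m$ divides every element of $\overline I$.

The elements with $a=\epsilon=0$ span a space of dimension $2^m>80mD$, which must
meet $\overline I$ nontrivially. Hence $\overline\Gamma_m\in\F_2[w]$. Those with
$i\leq40D$ span a space of dimension $2m(40D+1)>80mD$, which also meets
$\overline I$ nontrivially. Hence $\deg\overline\Gamma_m\leq40D$.

A factor of $\Gamma_m$ which vanishes at a point of $E$ vanishes on some $E_j$. Its
reduction is a nonzero polynomial in $w$ vanishing on $W$, so it has degree at
least $D$.
\end{proof}

\begin{lemma}\label{lm:bezout}
There are at most $8m2^m$ points of $E$ at which $\Gamma_m$ does not vanish.
\end{lemma}

\begin{proof}
Choose $F_1,F_2\in I_m$ such that the quotients $H_i:=F_i/\Gamma_m$ are coprime.
Let $b:=2^{m+1}$ and $d:=\max_i\deg_zH_i<b$. Consider the $\Q[c]$-linear map
\[(A_1,A_2)\longmapsto A_1F_1+A_2F_2,\qquad\deg_zA_i<b.\]
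Over $\Q(c)$ its kernel has dimension $b-d$, so its rank is $b+d$. Suppose that $s$
points of $E\setminus\{\Gamma_m=0\}$ lie above $c'$. They are common zeros of $H_1$
and $H_2$, so the rank at $c=c'$ is at most $b+d-s$. Every minor of size $b+d$ then
vanishes to order at least $s$ at $c'$. It suffices to bound the degree of a
nonzero minor in suitable bases.

Let $y_j:=f_c^j(z)$. The squarefree monomials in the $y_j$ are monic in $z$, with
exactly one in each degree, and we use them as bases. Give weight $2$ to $c$ and
weight $1$ to each $y_j$. The relations $y_j^2=y_{j+1}-c$ expand any monomial in
these bases without increasing the weight. The $F_i$ have weight at most $3m-1$,
and the basis elements of degree less than $b$ have weight at most $m+1$. So the
entries of the matrix have degree at most $2m$ in $c$, and the minors have degree
at most $2b\cdot2m=8m2^m$.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:centers}}

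\begin{proof}[Proof of Theorem~\ref{tm:degcenter}]
Let $m\geq1$ be the least integer with $2^m>80mD$, so that $2^m\leq160mD$ and
$m\leq C\log2D$. Set $m':=m+40$. If $nD\leq8m'2^{m'}$, then $n\leq Cm^2$ and we are
done. Otherwise, by Lemma~\ref{lm:bezout}, some $\Q$-irreducible component $Z$ of
$\{\Gamma_{m'}=0\}$ meets $E$.

We have $z\circ\mathbf f^i=z+w_0+\cdots+w_{i-1}$ and
$w_j\circ\mathbf f^i=w_{j+i}$. So $F\circ\mathbf f^i\in I_{m'}$ for $F\in I_m$ and
$0\leq i\leq40$. As $\mathbf f$ is finite, the $41$ curves $\mathbf f^i(Z)$ are
$\Q$-irreducible components of $\{\Gamma_m=0\}$, and they meet $E$. By
Lemma~\ref{lm:few}, two of them coincide. So one of them, say $Z'$, is invariant
under an iterate of $\mathbf f$.

The equation of $Z'$ reduces to a nonconstant polynomial in $w$, hence is not a
polynomial in $c$ alone. The iterate therefore permutes the finite generic fiber
of $Z'$ over the $c$-line. By the irreducibility of dynatomic curves, $Z'=Y_l$ for
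some $l$, and $n|l$ because $Z'$ meets $E$. Since $\Phi_l$ divides a nonzero
element of $V_m$, we get $2^{n-1}\leq\nu(l)<2^{m+1}$, so $n\leq m+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tm:centers}]
Let $c$ have period $n$. For each conjugate $c'$, Lemma~\ref{lm:Prz} gives
\[5^{-n}\leq|Q_n(\alpha)-Q_n(c')|\leq4^n|\alpha-c'|.\]
Apply Lemma~\ref{lm:nearest} with $\eta=20^{-n}$, and bound $n$ by
Theorem~\ref{tm:degcenter}.
\end{proof}

\section{Galois orbits of Misiurewicz parameters}\label{sec:mis}

Theorem~\ref{tm:Sil} is much weaker than Przytycki's estimate. To use it, we need
Galois orbits which fill a definite proportion of their type.

\begin{theorem}\label{tm:degmis}
There is $n_0\geq2$ such that every Misiurewicz parameter $c$ of type $(k,n)$ with
$n\geq n_0$ satisfies $D(c)\geq\frac1{12}\deg\G_{k,n}$. If moreover $k\geq5$, then
$P_c=\G_{k,n}$.
\end{theorem}

For $n<n_0$ we have $D(c)\geq M_{k,n}\geq2^{k-2}$ by Theorem~\ref{tm:BG}. So there
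is an absolute constant $\theta>0$ such that all Misiurewicz parameters satisfy
\begin{equation}\label{eq:proportion}
D(c)\geq\theta\,2^{k+n}.
\end{equation}

\subsection{Derivatives along the cycle}
For a Misiurewicz parameter $c\in\C$ with postcritical cycle
$(z_j)_{j\in\Z/n\Z}$, set
\[\rho:=\prod_j2z_j\qquad\text{and}\qquad\Pi:=\prod_j\max(1,|2z_j|).\]

\begin{lemma}\label{lm:lyap}
As $n\to\infty$, uniformly in $c$, all but a proportion $o(1)$ of the conjugates of
$c$ satisfy
\[\frac1n\log\Pi\leq\log2+\frac14+o(1)\qquad\text{and}\qquad
\frac1n\log|\rho|\geq\log2-o(1).\]
\end{lemma}

\begin{proof}
Let $I(c):=n^{-2}\sum_{i\neq j}\log|z_i-z_j|$. Consider Misiurewicz parameters
$c_l\to c_\infty$ whose periods tend to infinity, and assume that the uniform
measures on their cycles converge to a measure $\omega$. Then $\omega$ is
supported on the filled Julia set of $f_{c_\infty}$, which has capacity $1$.
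Truncating the logarithm gives
\[\limsup_{l\to\infty}I(c_l)\leq\iint\log|x-y|\,d\omega(x)\,d\omega(y)\leq0.\]
By compactness, $I\leq o(1)$ uniformly as $n\to\infty$. The average of $I$ over the
conjugates of $c$ is nonnegative, since $\prod_{i\neq j}(z_i-z_j)$ is a nonzero
algebraic integer. Hence $I=o(1)$ for all but a proportion $o(1)$ of the
conjugates.

If $I(c_l)\to0$ above, then $\omega$ is the equilibrium measure, and its potential
is the Green function $g$ of the filled Julia set. For $|y|=1/2$,
\eqref{eq:koebe} gives $g(y)=\frac12g(c_\infty+y^2)\leq\frac14$. Therefore
\[\int\log|2z|\,d\omega=\log2,\qquad
\int\log^+|2z|\,d\omega=\log2+\int_0^{2\pi}g(e^{it}/2)\frac{dt}{2\pi}
\leq\log2+\frac14.\]
Both integrands are upper semicontinuous. By compactness again, the conjugates
with $I=o(1)$ satisfy the bound on $\Pi$, and also
$\frac1n\log|\rho|\leq\log2+o(1)$.

Finally, $\frac1n\log|\rho|\leq\log4$ for every conjugate. Its average is at least
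$\log2$, since $\rho/2^n$ is a nonzero algebraic integer. The lower bound follows
from Markov's inequality.
\end{proof}

\subsection{Taylor coefficients on the dynatomic curve}
Fix a Misiurewicz parameter of type $(k,n)$ and degree $D$, and write
$M:=M_{k,n}$. Let $E\subset Y_n$ be the set of pairs $(c',z)$, where $c'$ is a
conjugate and $z$ is in its postcritical cycle. This set consists of $n$ Galois
orbits of size $D$.

Let $\Psi(c,z):=f_c^n(z)-z$ and
$\mathbf v:=(\partial_z\Psi,-\partial_c\Psi)$. At $x\in E$, the first coordinate
of $\mathbf v$ is $\rho-1\neq0$. So $\{\Psi=0\}$ is smooth at $x$, coincides with
$Y_n$ near $x$, and has tangent vector $\mathbf v(x)$.

Suppose that $F\in\Z[c,z]$ vanishes on $Y_n$ to order at least $t$ at $x$. Choose a
formal parametrization $\psi$ of $Y_n$ with $\psi(0)=x$ and
$\psi'(0)=\mathbf v(x)$, and let $F^{[t]}(x)$ be the coefficient of $s^t$ in
$F(\psi(s))$. This number does not depend on $\psi$. It lies in $\Q(x)$ and is
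compatible with Galois conjugation. Let $\|F\|$ be the maximum of $|F|$ on
$\Omega:=\{|c|\leq9/4,\ |z|\leq3\}$.

\begin{proposition}\label{prop:taylor}
If $n$ exceeds an absolute constant, there are numbers $r(c')>0$, indexed by the
conjugates, with $\prod_{c'}r(c')\geq e^{-6nD/5}$ and the following property. If
$F\in\Z[4c,2z]$ vanishes on $Y_n$ to order at least $t$ at every point of $E$, then
for all $x=(c',z)\in E$:
\begin{enumerate}
\item $F^{[t]}(x)/2^{nMt}$ is an algebraic integer;
\item $|F^{[t]}(x)|\leq\|F\|\,r(c')^{-t}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We choose a different parametrization at each place.

\emph{Odd primes.} Let $\pi$ be a coordinate of $\mathbf v(x)$ of largest absolute
value. The polynomial $\pi^{-2}\Psi(x+\pi X)$ has integral coefficients, and its
linear part has nonzero reduction. By the formal implicit function theorem, its
zero set has a parametrization $X(s)$ with integral coefficients, $X(0)=0$ and
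$X'(0)=\mathbf v(x)/\pi$. Taking $\psi=x+\pi X$ shows that $F^{[t]}(x)$ is integral.

\emph{The prime $2$.} Let $d:=[\F_2(\overline{c'}):\F_2]$. By \eqref{eq:frob}, $d$
divides $n$. By Theorem~\ref{tm:BG}, $c'$ has at least $dM$ conjugates over $\Q_2$,
and their reductions are Frobenius conjugates of $\overline{c'}$. By
\eqref{eq:frob} again, above each of them there are $n/d$ points $x'\in E$ with
$\overline{w(x')}=\overline{w(x)}$.

So, in Lemma~\ref{lm:disk}, the set $\phi(2\OO)$ contains at least $nM$ points of
$E$, including $x=\phi(\lambda_0)$. Take $\psi(s)=\phi(\lambda_0+as)$ with
$a:=2(\rho-1)/(1-\lambda_0)\in2\OO$. Then \eqref{eq:schwarz} gives
$F^{[t]}(x)\in a^t2^{(nM-1)t}\OO\subset2^{nMt}\OO$. This holds for all conjugates
of $x$, which proves (1).

\emph{Complex places.} By Cauchy's inequality, (2) holds with $r(c')=r$ if, for
each $x\in E$ above $c'$, we can take $\psi$ holomorphic from $\D(0,r)$ to
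$\Omega$. We give two such radii.

Let $\varepsilon:=6^{-n}$. The function $\frac12\Psi(x+\varepsilon X)$ is bounded by
$1$ on the unit bidisk. Its gradient at $0$ has sup norm
$m:=\varepsilon\|\mathbf v(x)\|/2\leq1$. By Rouch\'e's theorem, its zero set
contains a graph through $0$ over a disk of radius $m/C$, in the coordinate where
$\mathbf v(x)$ is largest. This gives the radius
\begin{equation}\label{eq:crude}
r=36^{-n}/(2C).
\end{equation}

For the second radius, we look for a cycle $(z_j+\xi_j)$ of $f_{c'+\delta}$, that
is, for a solution of
\[\xi_{j+1}-2z_j\xi_j=\delta+\xi_j^2\qquad(j\in\Z/n\Z).\]
Going once around the cycle shows that the linear operator $\mathcal L$ on the left
has an inverse of sup norm at most $B:=n\Pi/|\rho-1|$. Note that $B\geq n/2\geq1$.
For $|\delta|\leq1/(8B^2)$, the map $\xi\mapsto\mathcal L^{-1}(\delta+\xi^2)$ is a
$\frac12$-contraction of the ball $\|\xi\|\leq1/(4B)$ into itself. Its fixed point
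is holomorphic in $\delta$. Setting $\delta=(\rho-1)s$ gives the radius
\begin{equation}\label{eq:fine}
r=\frac{|\rho-1|}{8n^2\Pi^2}.
\end{equation}

Use \eqref{eq:fine} for the conjugates given by Lemma~\ref{lm:lyap}, and
\eqref{eq:crude} for the others. The average of $-\frac1n\log r(c')$ is then at
most $\log2+\frac12+o(1)$. Since $\log2+\frac12<\frac65$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{tm:degmis}}
Let $n\geq2$ be large enough for Proposition~\ref{prop:taylor}. Then $M\geq2$, so
\[\kappa:=n\left(M\log2-\tfrac65\right)>0.\]
Write $\nu:=\nu(n)$. For a large number $H$, let $\mathcal F$ be the set of
polynomials
\[\sum_{0\leq a\leq H/\log9}\ \sum_{0\leq i<\nu}m_{a,i}(4c)^a(2z)^i,\qquad
m_{a,i}\in\Z\cap[0,9^{-a}e^H].\]
We have $\log|\mathcal F|\geq\nu H^2/(2\log9)$. Any difference $F$ of two elements
of $\mathcal F$ satisfies $\|F\|\leq A:=\nu6^\nu(H+1)e^H$.

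Call two elements $t$-equivalent if their difference vanishes on $Y_n$ to order at
least $t$ at every point of $E$. As $\Phi_n$ is irreducible of degree $\nu$ in $z$,
distinct elements are not $t$-equivalent for large $t$.

Inside the $t$-class of $F_0$, the $(t+1)$-class of $F$ is determined by the
numbers $(F-F_0)^{[t]}(x)$, for one point $x$ in each of the $n$ Galois orbits. By
Proposition~\ref{prop:taylor}, Lemma~\ref{lm:pack} applies to each of these numbers
with $T\leq Ae^{-\kappa t}$. So a $t$-class splits into at most
$(3Ae^{-\kappa t})^{nD}$ classes if $\kappa t\leq\log A$, and does not split
otherwise. As $H\to\infty$, we obtain
\[\frac{\nu H^2}{2\log9}\leq nD\sum_{0\leq t\leq(\log A)/\kappa}(\log3A-\kappa t)
=(1+o(1))\frac{nDH^2}{2\kappa}.\]
Since $\deg\G_{k,n}=M\nu/2$, this yields
\[\frac D{\deg\G_{k,n}}\geq\frac1{\log3}\left(\log2-\frac6{5M}\right).\]
The right side exceeds $1/12$ for $M\geq2$. If $k\geq5$, then $M\geq15$ and it
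exceeds $1/2$. This applies to every irreducible factor of $\G_{k,n}$, so in that
case there is only one.\qed

\section{Integrality over number fields}\label{sec:general}

We now combine the degree bounds with the distance estimates to prove
Theorem~\ref{tm:general}. By Theorem~\ref{tm:centers} and
Lemma~\ref{lm:criterion}, only finitely many centers are $S$-integral relative to
$\alpha$. It remains to consider Misiurewicz parameters.

\subsection{Bounded preperiod or bounded period}
Suppose that (1) fails. Then there is a sequence of distinct $S$-integral
Misiurewicz parameters $c$ along which $k$ or $n$ is constant. Fix an embedding
$K\subset\C$ given by Lemma~\ref{lm:criterion}, so that $\alpha\in\partial\M$.

The polynomial $F:=Q_{k+n}-Q_k$ has degree $d:=2^{k+n-1}$ and is divisible by
$P_c$. We claim that $\log|F(\alpha)|\geq-o(d)$. If $k$ is constant, this is
Theorem~\ref{tm:Sil} with $\gamma=Q_k(\alpha)$. If $n$ is constant, then
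$F(\alpha)=\prod_\gamma(Q_k(\alpha)-\gamma)$, where $\gamma$ runs over the roots of
$f_\alpha^n(z)-z$ with multiplicity, and the same theorem applies to each factor.

Since $|F|\leq4$ on $\M$, the maximum principle gives $\log|F|\leq dG+\log4$ on
$\C$. By Jensen's formula and \eqref{eq:koebe},
\[D(c)\,\Sigma_\delta(c)\leq\sum_{F(x)=0}\log^+\frac\delta{|x-\alpha|}
\leq d\sqrt\delta+\log4-\log|F(\alpha)|\leq d\sqrt\delta+o(d).\]
By \eqref{eq:proportion}, $\limsup\Sigma_\delta(c)\leq\sqrt\delta/\theta$. Now
\eqref{eq:split} and Theorem~\ref{tm:FRL} give
\[\liminf\frac1{D(c)}\log|P_c(\alpha)|\geq-\sqrt\delta/\theta\]
for every $\delta>0$. This contradicts the choice of the embedding.\qed

\subsection{Sparsity of the remaining types}
Call a Misiurewicz type $(k,n)$ of length $L:=k+n$ \emph{exceptional} for an
embedding $K\subset\C$ if some parameter of this type is within
$\exp(-2^{L/10})$ of $\alpha$. If $\alpha\in\partial\M$ and the type of $c$ is not
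exceptional, Lemma~\ref{lm:nearest} and \eqref{eq:proportion} give
\[\frac1{D(c)}\log|P_c(\alpha)|=O(2^{-L/40}).\]
By Lemma~\ref{lm:criterion}, all but finitely many types in $\mathcal T$ are
therefore exceptional for one of the $[K:\Q]$ embeddings.

Suppose that two distinct types, of lengths $L\leq L'$, are exceptional for the
same embedding. Lemma~\ref{lm:sep} gives $C_0^{-L'}\leq2\exp(-2^{L/10})$. Hence
$L'\geq2^{L/11}$ once $L$ is large. So each embedding has $O(\log^*X)$ exceptional
types of length at most $X$, which proves (2).\qed

\section{Integrality relative to a rational parameter}\label{sec:rational}

Theorem~\ref{tm:rational} reduces to the following statement about the values of
Misiurewicz polynomials. In this section, constants may depend on $\alpha$.

\begin{proposition}\label{prop:values}
Let $\alpha\in\Q\setminus\Z$ and let $S_0$ be a finite set of primes. If $k$ and
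$n$ are both large enough, the numerator of $\G_{k,n}(\alpha)$ has a prime factor
outside $S_0$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{tm:rational}]
If $\alpha$ is an integer, then $\alpha\notin\M$ and Lemma~\ref{lm:criterion}
applies. Otherwise, let $S_0$ be the set of primes below $S$. If $c$ is
$S$-integral relative to $\alpha$, all prime factors of the numerator of
$P_c(\alpha)$ are in $S_0$. By Theorem~\ref{tm:degmis} and
Proposition~\ref{prop:values}, $\min(k,n)$ is bounded. We conclude by
Theorem~\ref{tm:general}(1).
\end{proof}

\subsection{Small primes}
Let $b\geq2$ be the denominator of $\alpha$. The numerator of $\G_{k,n}(\alpha)$ is
the integer $N_{k,n}:=b^{\deg\G_{k,n}}\G_{k,n}(\alpha)$, which is prime to $b$.

\begin{lemma}\label{lm:small}
If a prime $q$ divides $N_{k,n}$, then $\min(k,n)\leq q$.
\end{lemma}

\begin{proof}
Some parameter $c$ of type $(k,n)$ is congruent to $\alpha$ modulo a prime above
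$q$. Let $z_j:=Q_j(c)$. The reduced orbit lies in $\F_q$. Let $n'\leq q$ be its
period, and assume $k>q$. The reductions of $z_{k-1}$ and $z_{k+n-1}=-z_{k-1}$ are
periodic and have the same image, so they are equal. Thus $2z_{k+n-1}\equiv0$, and
$z_k$ reduces to a simple root of $f_c^n(z)-z$. The roots $z_k$ and $z_{k+n'}$ are
congruent, hence equal, and $n\leq n'$.
\end{proof}

It remains to show that $N_{k,n}\neq\pm1$ when $k$ and $n$ are large.

\subsection{Two-adic logarithms}
From now on, $\ord$ is the valuation of $\Q_2$ and $\log:\Q_2^*\to4\Z_2$ is the
$2$-adic logarithm with $\log2=0$. We have $\ord\log(1+x)\geq\ord x$, with equality
when $\ord x\geq2$. Set $a_j:=Q_j(\alpha)$ and
\[B_{j,m}:=b^{2^{j+m-1}}(a_{j+m}+a_j)\qquad(j\geq0,\ m\geq1).\]
These numbers are nonzero because $\alpha$ is not PCF. By \eqref{eq:G},
\begin{equation}\label{eq:N}
N_{k,n}=\prod_{m|n}\left(B_{k-1,m}/B_{0,m}^\chi\right)^{\mu(n/m)}.
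\end{equation}

\begin{lemma}\label{lm:logs}
There are $j_1\geq2$ and numbers $\ell_{j,m}\in\Q_2$, defined for $j=0$ and for
$j\geq j_1$, such that $\log B_{j,m}-\ell_{j,m}$ depends only on $j$ and on the
parity of $m$, and one of the following holds.
\begin{itemize}
\item[(a)] There is $\Lambda\in\Q_2^*$ with
$\ord(\ell_{j,m}-2^{j+m}\Lambda)\geq\frac32(j+m)-C$ for all $j,m$.
\item[(b)] There is an integer $h\geq1$ with $\ord\ell_{j,m}=2^{j-1}(2^m-1)h$ for
$j\geq j_1$, and $\ord\ell_{0,m}=(2^m-1)h-1$ for $m\geq2$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume first that $b$ is odd. The map $f_\alpha^2$ preserves $2\Z_2$, and
\[f_\alpha^2(x)-f_\alpha^2(y)=(x-y)(x+y)(x^2+y^2+2\alpha).\]
For $x,y\in2\Z_2$, the product of the last two factors is divisible by $4$, and by
$8$ if $x\equiv y\pmod4$. So $f_\alpha^2$ has a fixed point $\gamma_0\in2\Z_2$, and
its orbit $\gamma_i:=f_\alpha^i(\gamma_0)$ satisfies
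$\ord(a_i-\gamma_i)\geq\frac32i-C$.

If $\gamma_i+\gamma_{i'}=0$, these two periodic points have the same image, so both
are $0$. This is impossible since $\alpha$ is not PCF. Hence
$\ord(\gamma_{j+m}+a_j)$ is bounded for $j=0$ and for $j$ large. Then (a) holds with
\[\ell_{j,m}:=\log B_{j,m}-\log(\gamma_{j+m}+a_j),\qquad
\Lambda:=\tfrac12\log b\neq0.\]

Assume now that $h:=\ord b\geq1$, so that $\ord a_i=-2^{i-1}h$ for $i\geq1$. Take
$\ell_{j,m}:=\log B_{j,m}$. We have $\ell_{0,i+1}=2\ell_{0,i}+t_i$, where
$t_i:=\log(1+\alpha/a_i^2)$ has valuation $(2^i-1)h$ for $i\geq2$. So
$\Lambda:=\lim2^{-i}\ell_{0,i}$ exists, and
\[\ell_{0,i}-2^i\Lambda=-\sum_{l\geq i}2^{i-l-1}t_l\]
has valuation $(2^i-1)h-1$ for $i\geq2$. For $j\geq2$ we have
$\ell_{j,m}=\ell_{0,j+m}+\log(1+a_j/a_{j+m})$. The last term has valuation
$2^{j-1}(2^m-1)h$, which is less than $(2^{j+m}-1)h-1$. Thus (a) holds if
$\Lambda\neq0$, and (b) holds if $\Lambda=0$.
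\end{proof}

\subsection{Proof of Proposition~\ref{prop:values}}
Write $j:=k-1$, and suppose that $N_{k,n}=\pm1$ along a sequence with
$j,n\to\infty$. Let $R$ be the product of the primes dividing $n$, let $s:=n/R$,
and set
\[U_j(n):=\sum_{t|R}\mu(t)\,\ell_{j,st}.\]
For $n\geq3$, the sums of $\mu(n/m)$ over the even divisors and over the odd
divisors $m$ of $n$ both vanish. Hence
$\sum_{m|n}\mu(n/m)\log B_{j,m}=\mu(R)U_j(n)$, and similarly for $j=0$. So
\eqref{eq:N} gives $U_j(n)=\chi U_0(n)$.

After increasing $j_1$, the function $m\mapsto\ord\ell_{j,m}$ is finite and strictly
increasing for $m\geq1$ when $j\geq j_1$, and for $m\geq j_1$ when $j=0$. In case
(a) it equals $j+m+\ord\Lambda$ in these ranges. In particular
$\ord U_j(n)=\ord\ell_{j,s}$ is finite and tends to infinity. So $\chi=1$, that is,
\begin{equation}\label{eq:U}
n\,|\,j\qquad\text{and}\qquad U_0(n)=U_j(n).
\end{equation}

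For $j$ large and $m\geq j_1$, we have
\begin{equation}\label{eq:match}
\ord\ell_{0,m}=\ord\ell_{j,s}\quad\Longrightarrow\quad
\text{case (a) holds and }m=j+s.
\end{equation}
Indeed, in case (b) the equality would force $m\geq j-1$ and then $2^{j-1}|h+1$. If
$s\geq j_1$, then $\ord U_0(n)=\ord\ell_{0,s}$, and \eqref{eq:U} contradicts
\eqref{eq:match}. So $s<j_1$. Passing to a subsequence, we may assume that $s$ is
constant, and so is the set of primes less than $j_1$ which divide $R$. Note that
$R\to\infty$.

We now compare a term $(j,n)$ of the sequence with a much later term $(j',n')$,
where $n'=sR'$. By \eqref{eq:U},
\begin{equation}\label{eq:two}
\sum_t\mu(t)\left(\mathbf 1_{t|R}-\mathbf 1_{t|R'}\right)\ell_{0,st}
=U_j(n)-U_{j'}(n').
\end{equation}
Let $p\geq j_1$ be the least prime dividing exactly one of $R$ and $R'$. The two
sides of \eqref{eq:two} have valuations $\ord\ell_{0,sp}$ and $\ord\ell_{j,s}$. By
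\eqref{eq:match}, we are in case (a) and $sp=j+s$. Thus $p>j/s\geq R$. It follows
that $R|R'$, and that $R$ and $R'$ have the same least prime factor $p_1$. In
particular $p_1$ is eventually constant along the sequence. Set $u:=s(p_1-1)$.

In \eqref{eq:two}, the nonzero terms with $t<2p$ are those where $t$ is a prime
factor of $R'$ with $t\geq p$, and they have coefficient $1$. Divide
\eqref{eq:two} by $2^{j+s}\Lambda$ and apply (a). If $j$ is large and $j'$ is much
larger, we obtain
\[\sum_{\substack{t\text{ prime},\ t|R'\\ p\leq t<2p}}2^{s(t-p)}
\equiv\sum_{t|R}\mu(t)\,2^{s(t-1)}\pmod{2^{u+2}}.\]
The primes on the left are odd, so the left side is a sum of distinct powers of
$4$. Its binary digits in odd positions are zero.

The right side is congruent to $1-2^u$ modulo $2^{u+1}$. If $u$ is odd, its digit in
position $u$ is $1$, a contradiction. If $u$ is even, then $s\geq2$ or $R$ is odd,
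so the terms with $t>p_1$ are divisible by $2^{u+2}$. The right side is then
congruent to $1+2^u+2^{u+1}$ modulo $2^{u+2}$, and its digit in position $u+1$ is
$1$. This is again a contradiction.\qed

\begin{thebibliography}{CDT}

\bibitem[BIR]{BIR} M.~Baker, S.~Ih and R.~Rumely, \emph{A finiteness property of
torsion points}, Algebra Number Theory 2 (2008), 217--248.

\bibitem[BG]{BG} R.~L.~Benedetto and V.~Goksel, \emph{Misiurewicz polynomials and
dynamical units, Part I}, arXiv:2201.07868.

\bibitem[BI]{BI} R.~L.~Benedetto and S.~Ih, \emph{A finiteness property of
postcritically finite unicritical polynomials}, arXiv:2010.15941.

\bibitem[Bo]{Bo} T.~Bousch, \emph{Sur quelques probl\`emes de dynamique
holomorphe}, th\`ese, Universit\'e Paris-Sud, 1992.

\bibitem[BEK]{BEK} X.~Buff, A.~Epstein and S.~Koch, \emph{Rational maps with a
preperiodic critical point}, preprint, 2018.

\bibitem[BT]{BT} X.~Buff and Tan Lei, \emph{The quadratic dynatomic curves are
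smooth and irreducible}, in Frontiers in Complex Dynamics, Princeton University
Press, 2014.

\bibitem[CDT]{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The linear
independence of $1$, $\zeta(2)$, and $L(2,\chi_{-3})$}, arXiv:2408.15403.

\bibitem[DH]{DH} A.~Douady and J.~H.~Hubbard, \emph{\'Etude dynamique des
polyn\^omes complexes}, Publ. Math. Orsay, 1984--1985.

\bibitem[FRL]{FRL} C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution
quantitative des points de petite hauteur sur la droite projective}, Math. Ann.
335 (2006), 311--361; corrigendum, Math. Ann. 339 (2007), 799--801.

\bibitem[GV]{GV} T.~Gauthier and G.~Vigny, \emph{Distribution of postcritically
finite polynomials II: speed of convergence}, J. Mod. Dyn. 11 (2017), 57--98.

\bibitem[Go]{Go} V.~Goksel, \emph{On the orbit of a post-critically finite
polynomial of the form $x^d+c$}, Funct. Approx. Comment. Math. 62 (2020), 95--104.

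\bibitem[Me]{Me} J.~Mello, \emph{Dobrowolski-type lower bounds for canonical
heights of polynomials of Frobenius type}, arXiv:2611.32713.

\bibitem[Ok]{Ok} Y.~Okuyama, \emph{Equidistribution of rational functions having a
superattracting periodic point towards the activity current and the bifurcation
current}, Conform. Geom. Dyn. 18 (2014), 217--228.

\bibitem[PR]{PR} R.~Padhy and S.~S.~Rout, \emph{Quantitative bounds on integrality
for post-critically finite maps}, arXiv:2603.16521.

\bibitem[PZ]{PZ} A.~Perelli and U.~Zannier, \emph{On recurrent mod $p$ sequences},
J. Reine Angew. Math. 348 (1984), 135--146.

\bibitem[Pe]{Pe} C.~Petsche, \emph{$S$-integral preperiodic points for dynamical
systems over number fields}, Bull. Lond. Math. Soc. 40 (2008), 749--758.

\bibitem[Pr]{Pr} F.~Przytycki, \emph{Lyapunov characteristic exponents are
nonnegative}, Proc. Amer. Math. Soc. 119 (1993), 309--317.

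\bibitem[Si]{Si} J.~H.~Silverman, \emph{Integer points, Diophantine approximation,
and iteration of rational maps}, Duke Math. J. 71 (1993), 793--829.

\bibitem[ST]{ST} L.~Szpiro and T.~J.~Tucker, \emph{Equidistribution and generalized
Mahler measures}, in Number Theory, Analysis and Geometry, Springer, 2012,
609--638.

\end{thebibliography}
\end{document}
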